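# Contracting Maps of Positively Curved Manifolds and the Sharp Ricci Condition

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $M^n$ and $N^m$ be closed Riemannian manifolds with $n>m$. Assume that $\sec_M\ge\kappa>0$, $\operatorname{Ric}_M\ge\mu$ and $\sec_N>-\kappa$. We ask how large the Ricci curvature of $N$ must be before a distance decreasing map $M\to N$ can be homotopically nontrivial. The mean curvature flow rules out such maps when $\operatorname{Ric}_N\le\mu+(n-m)\kappa$, and Lee, Tam and Wan observed that this condition misses the Hopf fibrations. We prove the same conclusion when $\operatorname{Ric}_N\le\mu+2(n-m)\kappa$, with no restriction on $n-m$. The constant $2$ is optimal, and equality holds for all Hopf fibrations and for the twistor fibrations of complex projective spaces. Under this condition, a smooth nontrivial distance non-increasing map is a Riemannian submersion with totally geodesic fibers. The proof uses a new quasilinear parabolic system that preserves a Lipschitz bound.

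## 1 Introduction

A map of small dilation between closed manifolds is null-homotopic. It is a basic problem in quantitative topology to decide, in terms of curvature, how small the dilation has to be. This paper treats the Lipschitz constant of maps from a positively curved manifold to a manifold of lower dimension.

Parabolic methods have been effective for this problem. Tsui and Wang [20] used the mean curvature flow to show that area decreasing maps between unit spheres are null-homotopic, confirming a conjecture of Gromov [8]. Their theorem was extended to variable curvature by Lee–Lee [11], Savas-Halilaj–Smoczyk [17] and Tsai–Tsui–Wang [19]. Lee and Wan [13] used the harmonic map heat flow to treat distance non-increasing maps when $\sec_N>0$ and the Ricci curvature of $M$ dominates that of $N$.

The closest result to ours is due to Lee, Tam and Wan [12]. Suppose that $n>m\ge3$, $\sec_M\ge\kappa$, $\operatorname{Ric}_M\ge\mu$, $\sec_N>-\kappa$ and

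$$\operatorname{Ric}_N\le \mu+(n-m)\kappa. \tag{1.1}$$

They prove that a smooth area non-increasing map $M^n\to N^m$ is null-homotopic or a Riemannian submersion. They reach the same conclusion if $\sec_M\ge\kappa>0$ and $(m-1)\sec_N\le(2n-m-1)\kappa$. They also point out that their theorem is not sharp, in that the Hopf fibration $S^{2k+1}\to\mathbb{CP}^k$ satisfies neither condition.

Indeed, consider the following Riemannian submersions, all normalized so that $\kappa=1$.

| $M\to N$ | $n-m$ | $\operatorname{Ric}_M$ | $\operatorname{Ric}_N$ |
|---|---|---|---|
| $S^{2k+1}\to\mathbb{CP}^k$ | $1$ | $2k$ | $2k+2$ |
| $\mathbb{CP}^{2k+1}\to\mathbb{HP}^k$ | $2$ | $4k+4$ | $4k+8$ |
| $S^{4k+3}\to\mathbb{HP}^k$ | $3$ | $4k+2$ | $4k+8$ |
| $S^{15}\to S^8(\frac12)$ | $7$ | $14$ | $28$ |

None of them is null-homotopic, since a null-homotopy would lift to a deformation of $M$ into a fiber. In each case $\operatorname{Ric}_N-\operatorname{Ric}_M=2(n-m)$, which is twice what (1.1) allows. We show that these examples give the correct constant for distance non-increasing maps.

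**Theorem A.** *Let $(M^n,g)$ and $(N^m,h)$ be closed connected Riemannian manifolds with $n>m\ge2$. Suppose that $\sec_M\ge\kappa>0$ and $\operatorname{Ric}_M\ge\mu\ge(n-1)\kappa$, and put*

$$\Lambda=\mu+2(n-m)\kappa .$$

*Assume that one of the following holds:*

*(i) $\operatorname{Ric}_N\le\Lambda$ and $\sec_N>-\kappa$;*

*(ii) $\sec_N\le\Lambda/(m-1)$.*

*Then every map $M\to N$ with Lipschitz constant less than $1$ is null-homotopic. A smooth map with Lipschitz constant at most $1$ is either null-homotopic or a Riemannian submersion with totally geodesic fibers. In the second case $\operatorname{Ric}_N\equiv\Lambda$, and every plane spanned by a horizontal and a vertical vector has curvature $\kappa$.*

The number $2$ cannot be increased, as one sees by slightly shrinking the target in any row of the table. If only the sectional curvature of $M$ is used, the equality case determines both manifolds up to coverings.

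**Corollary B.** *Let $M$ and $N$ be closed and connected, with $n>m\ge2$, $\sec_M\ge1$, $\sec_N>-1$ and $\operatorname{Ric}_N\le 3n-2m-1$. Suppose that $f:M\to N$ is smooth, distance non-increasing and not null-homotopic. Then $M$ has constant curvature $1$, and the lift of $f$ to the universal covers is a Hopf fibration, up to isometries.*

The hypothesis on the map is stronger than in [12]. We do not prove Theorem A for area non-increasing maps. Nor do we claim that $\Lambda$ is optimal for every individual pair $(n,m)$.

We deform the map by a system of the form

$$\partial_tf=a^{kl}\nabla_k\nabla_lf,\qquad a=\alpha(f^*h).$$

In a direction that $df$ stretches by $\lambda$, the diffusion coefficient is $\alpha(\lambda^2)$. The curvature terms of such a flow lead to the coefficient $\alpha(0)/\alpha(1)-1$ in front of $(n-m)\kappa$. This coefficient is $0$ for the harmonic map heat flow. It is $1$ for the mean curvature flow, where $\alpha(\lambda^2)=1/(1+\lambda^2)$. We use a regularization of

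$$\alpha(\lambda^2)=\frac{3-\lambda}{1+\lambda}.$$

The derivatives of $a$ produce quadratic terms of indefinite sign. The main point is that, for this choice of $\alpha$, the diffusion controls them.

The use of Hamilton's tensor maximum principle [9] to preserve $|df|<1$, followed by a strict subsolution and a blow-up argument, appears for the mean curvature flow in Wang [21]. We need the refinement of that principle due to Andrews [1]. We have no monotonicity formula for our system, so singularities are excluded by a Liouville theorem instead. Its proof uses the Krylov–Safonov estimates [10], a perturbation of subsolutions in the manner of Caffarelli [4], and a vector-valued comparison of the kind used by Savin [18].

In §2 we define the flow and prove two inequalities for its coefficients. The gradient estimates are derived in §3. Theorem A, Corollary B and the Liouville theorem are proved in §4. The basic evolution equation is computed in the appendix.

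## 2 Preliminaries

Fix $\epsilon\in(0,1]$, $c_0>0$ and $\delta\in\mathbb R$. Define

$$\alpha(s)=\frac{3-\ell}{1+\ell}=\frac4{1+\ell}-1,\qquad \ell=\sqrt{\frac{s+\epsilon}{1+\epsilon}} .$$

This function is positive and analytic on $(-\epsilon,2)$, and $1\le\alpha\le3$ on $[0,1]$. For a family of maps $f:M\times[0,T)\to N$, put

$$c(t)=c_0e^{2\delta t},\qquad G=c(t)\,f^*h .$$

We use $g$ to regard $G$ as a symmetric endomorphism of $TM$. Our flow is

$$\partial_tf=a^{kl}\nabla_k\nabla_lf,\qquad a=\alpha(G). \tag{2.1}$$

While $G<2g$, this is a strictly parabolic quasilinear system with smooth coefficients and scalar principal symbol. It therefore has a smooth short time solution for smooth initial data with $G<g$. We write $L=a^{kl}\nabla_k\nabla_l$. Note that $G<g$ means $\operatorname{Lip}f(\cdot,t)<c(t)^{-1/2}$.

At a given point, choose a $g$-orthonormal basis $e_1,\dots,e_n$ and a $c(t)h$-orthonormal basis $u_1,\dots,u_m$ such that

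$$df(e_i)=\lambda_iu_i\quad(i\le m),\qquad df(e_i)=0\quad(i>m),\qquad \lambda_1\ge\dots\ge\lambda_m\ge0 .$$

Write $\nabla df(e_j,e_k)=\sum_i f^i_{jk}u_i$, and set $\lambda_i=0$ and $f^i_{jk}=0$ for $i>m$. Unless otherwise stated, indices run from $1$ to $n$. Put

$$\ell_j=\sqrt{\frac{\lambda_j^2+\epsilon}{1+\epsilon}},\qquad a_j=\alpha(\lambda_j^2),\qquad 
D_{jk}=\frac{4}{(1+\epsilon)(1+\ell_j)(1+\ell_k)(\ell_j+\ell_k)} .$$

Then $-D_{jk}$ is the divided difference of $\alpha$ at $\lambda_j^2$ and $\lambda_k^2$.

Let $K^M_{ik}$ and $K^N_{ik}$ be the sectional curvatures of $g$ and $h$ on the planes $e_i\wedge e_k$ and $u_i\wedge u_k$. For $i\le m$ define

$$S_i=\sum_{k\ne i}a_kK^M_{ik}-\frac1c\sum_{k\le m,\ k\ne i}a_k\lambda_k^2K^N_{ik},$$

and set $S_i=0$ for $i>m$. The following identity is proved in the appendix.

**Proposition 2.1** *For a solution of (2.1) and each fixed $i$,*

$$\tfrac12\big((\partial_t-L)G\big)_{ii}=\lambda_i^2(\delta-S_i)-\sum_{j,k}\Big[a_k(f^j_{ik})^2+2D_{jk}\lambda_i\lambda_jf^j_{ik}f^i_{jk}\Big]. \tag{2.2}$$

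The next lemma is the reason for our choice of $\alpha$.

**Lemma 2.1** *If $\lambda_1\le1$, then for all $i,j,k$,*

$$a_j+a_k\ \ge\ 2D_{jk}(\lambda_j^2+\lambda_k^2)+D_{jk}^2\Big[\frac{\lambda_j^2(1-\lambda_j^2)}{a_k}+\frac{\lambda_k^2(1-\lambda_k^2)}{a_j}\Big], \tag{2.3}$$

$$\frac{a_j+a_k}{1+\epsilon}\ \ge\ \lambda_i\lambda_j(D_{jk}+D_{ik})+\lambda_i\lambda_k(D_{jk}+D_{ij}). \tag{2.4}$$

*Proof.* We have $\lambda_j\le\ell_j\le1$ and $1-\lambda_j^2=(1+\epsilon)(1-\ell_j^2)$. It therefore suffices to prove both inequalities with each $\lambda$ replaced by the corresponding $\ell$, and with the factors $1+\epsilon$ deleted from $D$ and from (2.4). Put $x=\ell_j$, $y=\ell_k$ and $z=\ell_i$. These numbers lie in $(0,1]$.

For (2.3), let $p=x/(x+y)$ and $q=y/(x+y)$. The left side minus the right side, multiplied by $(1+x)(1+y)$, equals

$$8-2(1-x)(1-y)-8(px+qy)-\frac{16p^2(1-x)}{3-y}-\frac{16q^2(1-y)}{3-x}.$$

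Since $p+q=1$, this is

$$p(1-x)\Big[6+2y-\frac{16p}{3-y}\Big]+q(1-y)\Big[6+2x-\frac{16q}{3-x}\Big].$$

The first bracket is nonnegative because $(6+2y)(3-y)=18-2y^2\ge16$. The second is handled in the same way.

For (2.4), let $X=1/(1+x)$, $Y=1/(1+y)$ and $B=xY^2+yX^2$. The left side is $4W$, where $W=X+Y-\frac12$. Since $z/(z+y)\le Y$ and $z/(z+x)\le X$, one quarter of the right side is

$$zXY+\frac1{1+z}\Big(\frac{xYz}{z+y}+\frac{yXz}{z+x}\Big)\le zXY+\frac B{1+z}.$$

The last expression is convex in $z$, so we need only compare it with $W$ at $z=0$ and $z=1$. That is, we need $B\le W$ and $B\le2(W-XY)$. The second inequality implies the first, because

$$W-2XY=-\tfrac12(2X-1)(2Y-1)\le0.$$

Now $2(W-XY)=1-2xyXY$. After clearing denominators, the second inequality becomes

$$x^2+y^2+x^3+y^3+x^2y^2\le1+x+y+2xy .$$

This is the sum of $x^2+y^2\le x+y\le 1+xy$, of $x^3+y^3\le x+y$, and of $x^2y^2\le xy$. □

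## 3 Gradient estimates

We first show that only the curvature terms can destroy the bound $G<g$.

**Theorem 3.1** *Let $f$ be a smooth solution of (2.1) with $G\le g$ on $M\times[0,t_0]$, where $t_0>0$. Then*

$$(\partial_t-L)\operatorname{tr}G\le2\sum_{i\le m}\lambda_i^2(\delta-S_i)-\epsilon\sum_{i,j,k}(f^i_{jk})^2 . \tag{3.1}$$

*Moreover, if $\lambda_1(x_0,t_0)=1$, then $S_1\le\delta$ at $(x_0,t_0)$.*

*Proof.* We sum (2.2) over $i$ and use $2f^j_{ik}f^i_{jk}\ge-(f^j_{ik})^2-(f^i_{jk})^2$. After relabeling and symmetrizing in $j,k$, the sum of the brackets in (2.2) is at least

$$\frac12\sum_{i,j,k}\Big[a_j+a_k-\lambda_i\lambda_j(D_{jk}+D_{ik})-\lambda_i\lambda_k(D_{jk}+D_{ij})\Big](f^i_{jk})^2 .$$

By (2.4) and $a_j\ge1$, each bracket here is at least $2\epsilon/(1+\epsilon)\ge\epsilon$. This proves (3.1).

Now suppose that $\lambda_1(x_0,t_0)=1$. Given numbers $\Gamma_{jk}$, choose a time independent vector field $v$ near $x_0$ with $v=e_1$ and $\nabla_kv=\sum_j\Gamma_{jk}e_j$ at $x_0$. The function $\phi=(g-G)(v,v)$ is nonnegative for $t\le t_0$ and vanishes at $(x_0,t_0)$. Hence $(\partial_t-L)\phi\le0$ there. At that point $(g-G)(e_1,\cdot)=0$ and $\nabla_kG_{1j}=f^1_{jk}+\lambda_jf^j_{1k}$, so

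$$\tfrac12\big((\partial_t-L)G\big)_{11}\ge\sum_{j,k}a_k\Big[2\Gamma_{jk}(f^1_{jk}+\lambda_jf^j_{1k})-(1-\lambda_j^2)\Gamma_{jk}^2\Big].$$

We take

$$\Gamma_{jk}=\gamma_{jk}f^1_{jk},\qquad \gamma_{jk}=1-\lambda_j^2D_{jk}/a_k .$$

Combining the last inequality with (2.2) gives

$$\delta-S_1\ge\sum_{j,k}\Big[a_k(f^j_{1k})^2+2\lambda_j(a_k\gamma_{jk}+D_{jk})f^j_{1k}f^1_{jk}+a_k\big(2\gamma_{jk}-(1-\lambda_j^2)\gamma_{jk}^2\big)(f^1_{jk})^2\Big].$$

Completing the square in $f^j_{1k}$ in each term, we obtain

$$\delta-S_1\ge\sum_{j,k}\Big[a_k-2\lambda_j^2D_{jk}-\frac{\lambda_j^2(1-\lambda_j^2)D_{jk}^2}{a_k}\Big](f^1_{jk})^2 .$$

Since $f^1_{jk}=f^1_{kj}$, the right side is nonnegative by (2.3). □

No assumption was made on the multiplicity of $\lambda_1$. Next we estimate the curvature terms. We write $s_+=\max(s,0)$.

**Lemma 3.1** *Under the hypotheses of Theorem A there are constants $\sigma>0$ and $C_0\ge1$, independent of $\epsilon$, $c$ and $f$, with the following property. If $G\le g$ and $c\ge\frac12$, then for $i\le m$,*

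$$S_i\ge\Lambda\Big(1-\frac1c\Big)_++\sigma\sum_{k\le m,\ k\ne i}(1-\lambda_k^2)-C_0\big(\sqrt\epsilon+(1-c)_+\big). \tag{3.2}$$

*Proof.* We have $|\ell_k-\lambda_k|\le\sqrt\epsilon$. Replacing $a_k$ by $(3-\lambda_k)/(1+\lambda_k)$ and $c$ by $\max(c,1)$ therefore changes $S_i$ by at most $C_0(\sqrt\epsilon+(1-c)_+)$. We make these replacements and put $b_k=a_k\lambda_k^2$. Then $a_k=3$ for $k>m$, and

$$a_k-1=\frac{2(1-\lambda_k)}{1+\lambda_k}\ge\frac{1-\lambda_k^2}2,$$

$$0\le1-b_k=\frac{(1-\lambda_k)(1+2\lambda_k-\lambda_k^2)}{1+\lambda_k}\le a_k-1 .$$

Let $\sum'$ denote the sum over $k\le m$ with $k\ne i$. On the domain,

$$\sum_{k\ne i}a_kK^M_{ik}=\operatorname{Ric}_M(e_i,e_i)+\sum_{k\ne i}(a_k-1)K^M_{ik}\ge\Lambda+\kappa\sum\nolimits'(a_k-1).$$

In case (i), choose $\kappa'\in[0,\kappa)$ with $\sec_N\ge-\kappa'$. Then

$$\sum\nolimits' b_kK^N_{ik}=\sum\nolimits'K^N_{ik}-\sum\nolimits'(1-b_k)K^N_{ik}\le\Lambda+\kappa'\sum\nolimits'(a_k-1).$$

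In case (ii) the same bound holds with $\kappa'=0$, since $0\le b_k\le1$. As $c\ge1$, the lemma follows with $\sigma=(\kappa-\kappa')/2$. □

## 4 Proof of Theorem A

*Proof.* There are five steps.

1. *Continuation.* Suppose that a smooth solution of (2.1) satisfies $G\le g$ on $M\times[0,T)$, with $T<\infty$. We claim that it extends smoothly past $T$.

   Assume first that $|\nabla df|$ is bounded. Then $|\partial_tf|$ is bounded too, and by interpolation $df$ is Hölder continuous in space and time. In local coordinates, each component of $f$ solves a linear parabolic equation whose coefficients and right side are Hölder continuous. Repeated use of the Schauder estimates [14] bounds all derivatives of $f$, and short time existence extends the solution.

   If $|\nabla df|$ is unbounded, choose $(x_j,t_j)$ with $t_j\to T$ and
   $$\beta_j=|\nabla df|(x_j,t_j)=\max_{M\times[0,t_j]}|\nabla df|\to\infty .$$
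   Use normal coordinates at $x_j$ for $g$, and at $f(x_j,t_j)$ for $c(t_j)h$, and set
   $$F_j(x,t)=\beta_jf(x/\beta_j,\ t_j+t/\beta_j^2).$$
   The maps $F_j$ and the derivatives $DF_j$, $D^2F_j$, $\partial_tF_j$ are locally uniformly bounded. By the same Schauder argument, a subsequence converges smoothly on compact sets to a map $F:\mathbb R^n\times(-\infty,0]\to\mathbb R^m$. This map solves
   $$\partial_tF=\alpha(DF^TDF)^{kl}\,\partial_k\partial_lF. \tag{4.1}$$
   The operator norm of $DF$ is at most $1$, the Hessian $D^2F$ is bounded, and $D^2F(0,0)\neq0$. This contradicts Theorem 4.1 below.

   Together with Theorem 3.1, the claim gives the following. *A solution that starts with $G<g$ continues to exist and to satisfy $G<g$, unless it reaches a first time at which $\lambda_1=1$ and $S_1\le\delta$ at some point.*

2. *Lipschitz constant less than one.* Fix a nontrivial homotopy class, and let $L_*$ be the infimum of the Lipschitz constants of its smooth members. A map with small enough Lipschitz constant has its image in a convex ball, so $L_*>0$. We claim that $L_*\ge1$.

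   Otherwise fix $L_1\in(L_*,1)$, put $\delta=\Lambda(1-L_1^2)/2$, and take $\epsilon$ with $C_0\sqrt\epsilon<\delta$. Choose $L_0\in(L_*,L_1)$ with $L_0e^{-\delta}<L_*$, and choose a smooth map in the class with Lipschitz constant less than $L_0$. Run (2.1) from this map with $c_0=L_0^{-2}$.

   While $G\le g$, Lemma 3.1 gives $S_1\ge2\delta-C_0\sqrt\epsilon>\delta$. By Step 1, the solution exists on $[0,1]$ and satisfies $G<g$. Thus
   $$\operatorname{Lip}f(\cdot,1)<L_0e^{-\delta}<L_*,$$
   a contradiction.

   A Lipschitz map with constant less than $1$ is homotopic to a smooth map with the same property. To see this, embed $N$ isometrically in a Euclidean space, mollify as in [7], and project back to $N$. This proves the first assertion of the theorem.

3. *Spreading a defect.* From now on $f_0$ is smooth and not null-homotopic, with $\operatorname{Lip}f_0\le1$. Then $|df_0|^2\le m$, and equality holds everywhere exactly when $f_0$ is a Riemannian submersion. Suppose that $m-|df_0|^2$ is positive somewhere.

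   For small $\epsilon$, run (2.1) from $f_0$ with
   $$c_0=1-\sqrt\epsilon,\qquad\delta=-5C_0\sqrt\epsilon,\qquad 0\le t\le\tau:=\frac1{4C_0}.$$
   On this interval $1-c\le\frac72\sqrt\epsilon$. While $G\le g$, Lemma 3.1 gives
   $$S_i\ge-\tfrac92C_0\sqrt\epsilon>\delta\qquad(i\le m).$$
   By Step 1, the solution exists on $[0,\tau]$ with $G<g$. By (3.1), the nonnegative function
   $$w=m-\operatorname{tr}G=\sum_{k\le m}(1-\lambda_k^2)$$
   satisfies $(\partial_t-L)w\ge0$. Also $w(\cdot,0)\ge m-|df_0|^2$.

   It follows that
   $$w(\cdot,\tau)\ge\theta>0,\qquad\text{with }\theta\text{ independent of }\epsilon. \tag{4.2}$$
   This is the quantitative strong maximum principle, and it uses only that the eigenvalues of $a$ lie in $[1,3]$. Indeed, in a coordinate chart let $\xi(t)$ be a linear path and put $\psi=r^2-|x-\xi(t)|^2$. On $\{\psi\ge0\}$ we have
   $$(\partial_t-L)(e^{-Kt}\psi^2)\le e^{-Kt}\big(-K\psi^2+C\psi-C^{-1}(r^2-\psi)\big)\le0$$
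   for large $K$, where $C$ and $K$ do not depend on $\epsilon$. So positive lower bounds for $w$ propagate along such tubes. Finitely many chains of tubes, starting from a ball on which $m-|df_0|^2>0$, cover $M\times\{\tau\}$. This gives (4.2).

4. *Using the defect.* Put
   $$\delta_1=\theta\min\Big\{\frac1{8m},\frac\sigma4\Big\},$$
   so that $\delta_1\le\frac18$. Fix $\epsilon$ in Step 3 so small that $\frac92C_0\sqrt\epsilon<\delta_1$. Restart (2.1) from $f(\cdot,\tau)$, with $c_0$ equal to the previous value $c(\tau)$ and with $\delta=\delta_1$.

   The new function $c$ is increasing, so $S_i\ge-\delta_1$ while $G\le g$. By (3.1), $(\partial_t-L)w\ge-4m\delta_1$. Hence $w\ge\theta/2$ for $t\le1$, as long as $G\le g$. At a point where $\lambda_1=1$, Lemma 3.1 now gives
   $$S_1>\sigma w-\delta_1\ge\frac{\sigma\theta}2-\delta_1\ge\delta_1 .$$
   By Step 1, the new solution exists on $[0,1]$ with $G<g$. At the final time,
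   $$c\ge(1-\tfrac72\sqrt\epsilon)\,e^{2\delta_1}\ge(1-\delta_1)(1+2\delta_1)>1 .$$
   We have deformed $f_0$ to a map with Lipschitz constant less than $1$, contrary to Step 2. Therefore $f_0$ is a Riemannian submersion.

5. *The fibers.* Let $A$ and $T$ be the O'Neill tensors of $f_0$. Let $U_1,\dots,U_{n-m}$ be an orthonormal vertical basis, and put $H=\sum T_{U_s}U_s$. For a horizontal unit vector $X$, set
   $$K_X=\sum_s\sec_M(X,U_s),\qquad|A_X|^2=\sum_s|A_XU_s|^2,\qquad|TX|^2=\sum_s|T_{U_s}X|^2 .$$
   The traces of O'Neill's formulas [2, Chapter 9] are
   $$K_X=\langle\nabla_XH,X\rangle-|TX|^2+|A_X|^2,$$
   $$\operatorname{Ric}_N(df_0X,df_0X)=\operatorname{Ric}_M(X,X)-K_X+3|A_X|^2 .$$
   Both (i) and (ii) imply $\operatorname{Ric}_N\le\Lambda$. Eliminating $|A_X|^2$, we get
   $$3\big(\langle\nabla_XH,X\rangle-|TX|^2\big)=2K_X+\operatorname{Ric}_M(X,X)-\operatorname{Ric}_N(df_0X,df_0X)\ge0. \tag{4.3}$$

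   The geodesic $\gamma$ with $\gamma'(0)=X$ stays horizontal. By (4.3), the function $\varphi=\langle H,\gamma'\rangle$ satisfies
   $$\varphi'\ge|T\gamma'|^2\ge\frac{\varphi^2}{n-m}$$
   on all of $\mathbb R$. A nonzero value of $\varphi$ would force blow-up in finite positive or negative time. So $\varphi\equiv0$ and $T\equiv0$, and the fibers are totally geodesic. Equality then holds in (4.3), which gives
   $$\sec_M(X,U)=\kappa,\qquad\operatorname{Ric}_M(X,X)=\mu,\qquad\operatorname{Ric}_N\equiv\Lambda \tag{4.4}$$
   for all horizontal unit vectors $X$ and vertical unit vectors $U$.

□

*Proof of Corollary B.* Apply Theorem A with $\kappa=1$ and $\mu=n-1$. By (4.4), every plane that contains a horizontal vector has curvature $1$.

Let $R'$ be the curvature tensor of $M$ minus the tensor of constant curvature $1$. For horizontal $X$ and arbitrary $V,W$, the nonnegative function $s\mapsto R'(X+sW,V,V,X+sW)$ vanishes at $s=0$. Thus $R'(X,V,V,W)=0$. By polarization and the Bianchi identity, $X$ lies in the nullity space of $R'$.

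On the open set where the nullity space has minimal dimension, it forms an integrable distribution [15]. There it contains all brackets of horizontal fields, and hence all vectors $A_XY$ with $X,Y$ horizontal. Since $T=0$, O'Neill's formula gives $|A_XU|^2=\sec_M(X,U)=1$ for unit $X$ and $U$. So the vectors $A_XY$ span the vertical space. The minimal dimension is therefore $n$, and $R'\equiv0$.

The lift of $f$ is a Riemannian submersion of the unit sphere with totally geodesic fibers. The fibers are connected because the base is simply connected. By the classification of Escobales [6] and Ranjan [16], such a submersion is a Hopf fibration up to isometries. □

It remains to prove the Liouville theorem used in Step 1. Write $Q_r=\overline B_r\times[-r^2,0]$. We use two results of Krylov and Safonov for uniformly parabolic operators $\partial_t-a^{kl}(x,t)\partial_k\partial_l$; see [10] and [14, Chapter VII]. The first is the interior Hölder estimate for bounded solutions. The second is the weak Harnack inequality: there is $p>0$ such that, for $0<s<1$, every nonnegative supersolution $w$ on $\mathbb R^n\times(-\infty,0]$ satisfies

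$$\Big(r^{-n-2}\int_{B_r\times(-r^2,-sr^2)}w^p\Big)^{1/p}\le C_s\inf_{B_r\times(-sr^2/2,\,0]}w . \tag{4.5}$$

In both results, the constants depend on the coefficients only through their ellipticity bounds.

**Theorem 4.1** *Let $F:\mathbb R^n\times(-\infty,0]\to\mathbb R^m$ be a smooth solution of (4.1). Suppose that $DF$ has operator norm at most $1$ and that $D^2F$ is bounded. Then $F$ is an affine function of $x$, independent of $t$.*

*Proof.* Write $a(P)=\alpha(P^TP)$ and $L=a(DF)^{kl}\partial_k\partial_l$. On the matrices $P$ of operator norm at most $1$, the map $a$ is Lipschitz and its values have eigenvalues in $[1,3]$. Define

$$E(r)=\frac1r\,\inf_l\ \sup_{Q_r}|F-l|,$$

where $l$ ranges over the affine maps of $x$.

We first show that $E(r)\to0$ as $r\to\infty$. Inequality (3.1) is pointwise, so it applies here with $\delta=S_i=0$. Together with the differentiated equation, it gives

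$$(\partial_t-L)|DF|^2\le-\epsilon|D^2F|^2,\qquad|(\partial_t-L)\partial_iF^j|\le C|D^2F|^2 .$$

Thus $|DF|^2$ and $|DF|^2+\epsilon C^{-1}\partial_iF^j$ are bounded subsolutions. If $z$ is any one of them, then $\sup z-z$ is a nonnegative supersolution with infimum $0$. By (4.5), $z(rx,r^2t)\to\sup z$ locally in measure as $r\to\infty$. Taking differences, we find a constant matrix $P_0$ such that

$$DF(rx,r^2t)\to P_0\quad\text{in }L^1_{\rm loc}. \tag{4.6}$$

The maps $F_r(x,t)=r^{-1}\big(F(rx,r^2t)-F(0,0)\big)$ solve (4.1) and are $1$-Lipschitz in $x$. Each of them grows at most linearly on finite time intervals, so the maximum principle on $\mathbb R^n$ applies to its components. For $\rho>0$ we compare with the supersolutions $\rho+\rho^{-1}\big(|x-x_0|^2+6n(t-t_0)\big)$. This gives

$$|F_r(x_0,t)-F_r(x_0,t_0)|\le C|t-t_0|^{1/2}.$$

The family $F_r$ is therefore precompact under locally uniform convergence. By (4.6), every limit as $r\to\infty$ has the form $P_0x+b(t)$.

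Fix $t_0<0$ and $\eta>0$. Far along the converging sequence,

$$|F_r(x,t_0)-P_0x-b(t_0)|\le\eta(1+|x|^2)\quad\text{on }\mathbb R^n .$$

Comparison with $\eta\big(1+|x|^2+6n(t-t_0)\big)$, followed by $\eta\to0$, shows that $b$ is constant. Hence $E(r)\to0$.

Now suppose that $F$ is not an affine function of $x$ alone. Then $E(r)>0$ for large $r$, and we can choose $r_j\to\infty$ with

$$\eta_j:=E(r_j)\ge\tfrac12\sup_{r\ge r_j}E(r)>0 .$$

Let $l_j$ attain the infimum in $E(r_j)$, and let $P_j=Dl_j$. The operator norm of $P_j$ is at most $1+2\eta_j$. After passing to a subsequence, $P_j$ converges to a matrix $P_\infty$ of operator norm at most $1$. Put

$$v_j(x,t)=\frac{(F-l_j)(r_jx,r_j^2t)}{r_j\eta_j}.$$

Then

$$\sup_{Q_1}|v_j|=\inf_l\sup_{Q_1}|v_j-l|=1,\qquad\inf_l\sup_{Q_r}|v_j-l|\le2r\quad(r\ge1). \tag{4.7}$$

Comparing the best affine approximations on consecutive dyadic cylinders gives $|v_j|\le Cr(1+\log r)$ on $Q_r$ for $r\ge1$. Moreover,

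$$\partial_tv_j=L_jv_j,\qquad L_j=a(P_j+\eta_jDv_j)^{kl}\partial_k\partial_l .$$

By the Hölder estimate, a subsequence of $v_j$ converges locally uniformly to a map $v$.

We claim that $v$ solves $\partial_tv=a(P_\infty)^{kl}\partial_k\partial_lv$. Fix $r$, and let $\bar v$ solve this constant coefficient equation in $Q_r$, with $\bar v=v$ on the parabolic boundary. For $r'<r$, the map $\bar v$ is smooth on $Q_{r'}$. There

$$(\partial_t-L_j)|v_j-\bar v|^2\le-2|D(v_j-\bar v)|^2+C\big(|P_j-P_\infty|+\eta_j+\eta_j|D(v_j-\bar v)|\big),$$

with $C$ independent of $j$. By Young's inequality, the right side is bounded above by a constant that tends to $0$ as $j\to\infty$. The maximum principle then shows that $|v-\bar v|$ on $Q_{r'}$ is at most its maximum on the parabolic boundary of $Q_{r'}$. Letting $r'\to r$ gives $v=\bar v$, which proves the claim.

Since $|v|\le Cr(1+\log r)$ on $Q_r$, the derivative estimates for the heat equation give $D^2v=0$ and $\partial_tv=0$. So $v$ is an affine function of $x$. This contradicts the first part of (4.7). □

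## 5 Appendix

We derive (2.2). All inner products on the target are taken with respect to $c(t)h$. This metric has the same Levi-Civita connection as $h$, and its sectional curvatures are $K^N/c$. Write $f_i=df(e_i)$ and $f_{kl}=\nabla df(e_k,e_l)$.

The symmetry of $\nabla df$ and the Ricci identity give

$$(\nabla_i\nabla_kdf)(e_l)=(\nabla_k\nabla_ldf)(e_i)+R^N(f_i,f_k)f_l-df\big(R^M(e_i,e_k)e_l\big).$$

Differentiating (2.1), we obtain

$$\big((\nabla_t-L)df\big)(e_i)=\sum_{k,l}(\nabla_ia^{kl})f_{kl}+\sum_ka_k\Big[R^N(f_i,f_k)f_k-df\big(R^M(e_i,e_k)e_k\big)\Big]. \tag{5.1}$$

The inner product of the last sum with $f_i$ is $-\lambda_i^2S_i$.

In an eigenbasis, the derivative of a matrix function acts by multiplication with divided differences [3, Theorem V.3.3]. Hence

$$\nabla_ia^{kl}=-D_{kl}\nabla_iG_{kl}=-D_{kl}\big(\lambda_kf^k_{il}+\lambda_lf^l_{ik}\big).$$

By the symmetry of $D_{kl}$ and $f^i_{kl}$ in $k$ and $l$,

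$$\Big\langle\sum_{k,l}(\nabla_ia^{kl})f_{kl},\,f_i\Big\rangle=-2\sum_{j,k}D_{jk}\lambda_i\lambda_jf^j_{ik}f^i_{jk}. \tag{5.2}$$

Finally, $c'=2\delta c$ and the product rule give

$$\tfrac12\big((\partial_t-L)G\big)_{ii}=\delta\lambda_i^2+\big\langle((\nabla_t-L)df)(e_i),f_i\big\rangle-\sum_ka_k|f_{ik}|^2 .$$

Substituting (5.1) and (5.2) yields (2.2).
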